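# Wilks' theorem for empirical likelihood up to the breakdown dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Owen's empirical likelihood ratio for a $p$-dimensional mean degenerates when $p>n/2$, but its null distribution has been known only for $p=o(\sqrt n)$. We determine it for all $p\le \kappa_0n$, for any $\kappa_0<1/2$. After an explicit affine correction depending only on $n$ and $p$, the statistic is asymptotically $\chi^2_p$. The only distributional assumption is concentration of quadratic forms, which covers linear processes and all log-concave laws, with arbitrary covariance. It follows that the uncorrected Wilks theorem holds if and only if $p=o(n^{2/3})$, and its Bartlett-corrected form if and only if $p=o(n^{4/5})$. We also find the local power.

## 1. Introduction

Let $X_1,\dots,X_n$ be i.i.d. in $\mathbb R^p$, with mean $\mu$ and nonsingular covariance $\Sigma$. Owen's statistic is
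$$W(\mu_0)=-2\log\sup\Big\{\prod_i n\pi_i:\ \pi_i>0,\ \sum_i\pi_i=1,\ \sum_i\pi_iX_i=\mu_0\Big\},$$
with value $\infty$ if no such weights exist. Write $W=W(\mu)$.

### Previous results

For fixed $p$, $W\Rightarrow\chi^2_p$ [22]. The limit $(W-p)/\sqrt{2p}\Rightarrow N(0,1)$ was proved by Hjort, McKeague and Van Keilegom [10] for $p=o(n^{1/3})$. Chen, Peng and Qin [6] extended it to rates up to $o(n^{1/2})$, in a linear model with enough moments.

In the other direction, for every absolutely continuous law, the convex hull of the sample contains $\mu$ with probability at most $P(\mathrm{Bin}(n-1,\frac12)\ge p)$ [26]; see also [25]. Hence $W=\infty$ with probability tending to one if $\liminf p/n>1/2$.

Work on larger $p$ has changed the statistic. Lahiri and Mukhopadhyay [12] replace the constraint by a penalty, Chen, Pan, Yang and Zhou [5] add pseudo-observations, and Chang, Tang and Wu [3] use sparsity penalties. I know of no limit law for $W$ itself when $\sqrt n\ll p<n/2$, even for Gaussian data.

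For parametric likelihoods, the boundary $n^{2/3}$ appears in [23], and is proved sharp for logistic regression with null signal and Gaussian design in [4]. The boundaries $n^{2/3}$ and $n^{4/5}$ for normal-theory mean tests are in [9]. The theory of convex M-estimation with $p\asymp n$ gives first-order limits [8, 18], tests of finitely many coordinates [24], and central limit theorems for linear functionals of regularized estimators [15]. Calibrating $W$ requires a different kind of precision: its mean is of order $n$ and must be found to within $o(\sqrt n)$.

### Results

For $g\in\mathbb R$ and $q>0$ put
$$h=1+g,\quad r=\sqrt{h^2+4q},\quad u=\frac{h+r}2,\quad w=\frac1u,\quad L=\frac12\Big(1-\frac hr\Big),\quad M=\log u-\frac{qw^2}2 .$$
Let $\xi\sim N(0,1)$ and $\langle f\rangle=\langle f\rangle_{v,\tau}=\mathbb Ef(\sqrt v\,\xi,\tau)$. For $0<\kappa<1/2$ the system
$$\langle w\rangle=1,\qquad \langle L\rangle=\kappa \tag{1.1}$$
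has a unique solution $(v,\tau)\in(0,\infty)^2$ (Lemma 1). At this solution define
$$\ell(\kappa)=\langle\log u\rangle,\qquad \sigma^2(\kappa)=\langle M^2\rangle-\langle M\rangle^2-\frac{\kappa v^2}{2\tau^2}.$$
With $\kappa=p/n$, the corrected statistic is
$$W^*=p+\sqrt{\frac{\kappa}{2\sigma^2(\kappa)}}\;\big(W-2n\ell(\kappa)\big).$$

We write $|\cdot|$ for the Euclidean (Frobenius) norm of a vector, matrix or tensor, and $\|\cdot\|$ for the operator norm. With $Z=\Sigma^{-1/2}(X_1-\mu)$, our assumption is
$$\mathbb E\,|Z^\top KZ-\operatorname{tr}K|^k\le n\,|K|^k\quad\text{for all }K\in\mathbb R^{p\times p}. \tag{$Q_k$}$$

**Theorem A.** *For every $\kappa_0<1/2$ there is an integer $k$ such that, whenever $n\ge k$, $1\le p\le\kappa_0n$ and $(Q_k)$ holds,*
$$\sup_x\big|P(W^*\le x)-P(\chi^2_p\le x)\big|\le n^{-1/17}.$$
*In particular, if $p\to\infty$, then $(W-2n\ell(p/n))/(2\sqrt n\,\sigma(p/n))\Rightarrow N(0,1)$.*

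Nothing has to be estimated or resampled, and $\Sigma$ is unrestricted. The proof does not give an explicit $k$, the exponent $1/17$ is not optimized, and the window $p=n/2-o(n)$ is not treated.

Conditions like $(Q_k)$ are used in random matrix theory, for example in [17]. For large $n$, $(Q_k)$ holds in the following cases.

* $X_1=\mu+\Gamma\varepsilon$, where $\Gamma$ is any $p\times m$ matrix of rank $p$ and $\varepsilon$ has independent standardized entries with bounded $2k$-th moments [1, Lemma B.26]. This includes short- and long-range dependent linear processes.
* $Z$ has Poincaré constant $C_P=n^{o(1)}$. Indeed, two applications of the $L^k$ Poincaré inequality give $\|Z^\top KZ-\operatorname{tr}K\|_{L^k}\le C_kC_P|K|$. By [11], this includes every log-concave law.

Some such condition is needed. If $Z$ is $0$ or $N(0,2I)$ with probability $1/2$ each, then $Z$ is isotropic and sub-Gaussian, but $W$ already degenerates at $p/n=1/4$.

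Call a sequence of models *regular* if $\limsup p/n<1/2$ and each $(Q_k)$ holds for all large $n$. Let
$$\beta_n=1+\frac1{np}\Big(\frac12\mathbb E|Z|^4-\frac13|\mathbb EZ^{\otimes3}|^2\Big)$$
be the Bartlett factor [7, 14].

**Theorem B.** *Along a regular sequence, the Kolmogorov distance from $W$ to $\chi^2_p$ tends to zero if and only if $p=o(n^{2/3})$. The distance from $W/\beta_n$ to $\chi^2_p$ tends to zero if and only if $p=o(n^{4/5})$.*

**Theorem C.** *Along a regular sequence, let $p/n\to\kappa>0$, $\delta=\Sigma^{-1/2}(\mu-\mu_0)$ and $n|\delta|^2/\sqrt{2p}\to\vartheta<\infty$. Then*
$$\frac{W^*(\mu_0)-p}{\sqrt{2p}}\Rightarrow N\Big(\frac{\vartheta\tau}{\sigma\sqrt{2\kappa}},\,1\Big).$$
*The ratio of this shift to the shift $\vartheta\sqrt{1-\kappa}$ of Hotelling's test for Gaussian data tends to $1$ as $\kappa\to0$, and to $2\sqrt2/\pi\approx0.90$ as $\kappa\to1/2$.*

**Method.** We combine leave-one-out analysis, as developed for regression by El Karoui [8], with Stein's method. Two further ideas give the required precision. First, the optimality conditions let us write $W/2$ as a sum of $n$ terms whose Gaussian mean is stationary in $(v,\tau)$. Second, expanding in *two* independent observations turns the errors of size $n^{-1/2}$ into inner products of third-moment tensors, which have size $n^{-1+o(1)}$.

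## 2. The scalar system

Subscripts $g,q$ denote partial derivatives. Direct calculation gives
$$u=h+qw,\qquad r=u+qw,\qquad L=\frac{qw^2}{1+qw^2},\qquad \max(u,qw)\le|h|+\sqrt q,$$
$$w_g=-\frac Lq=-\frac1{u^2+q},\quad w_{gg}=\frac2{r^3},\quad qw_q=\frac1r-w<0,\quad L_{gg}=\frac{6qh}{r^5},\quad L_q=\frac h{r^3},$$
and $(\log u)_g=1/r$, $(\log u)_q=L/q$, $M_g=w$. We use $\langle gf\rangle=v\langle f_g\rangle$ and $\partial_v\langle f\rangle=\frac12\langle f_{gg}\rangle$.

Put $A=-\langle w_g\rangle$ and $B=\langle w^2\rangle$. Since $1-w=gw+qw^2$, a solution of (1.1) satisfies
$$A=\kappa/\tau,\qquad B/A=v/\tau. \tag{2.1}$$

Reflecting $h\mapsto-h$ gives $\langle hr^{-j}\rangle=\langle hr^{-j}(1-e^{-2h/v})1_{h>0}\rangle$. This is positive, and bounded away from zero on bounded subsets of $(0,\infty)^2$. Consequently
$$0<1-2\langle L\rangle\le P(|\xi|<v^{-1/2}), \tag{2.2}$$
$$\partial_v\langle w\rangle=\langle r^{-3}\rangle>0,\quad \partial_\tau\langle w\rangle<0,\quad \partial_v\langle L\rangle>0,\quad \partial_\tau\langle L\rangle=\langle hr^{-3}\rangle>0. \tag{2.3}$$
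The first and last derivatives in (2.3) are bounded away from zero on bounded sets.

**Lemma 1.**

*(a) System (1.1) has a unique solution. It is smooth in $\kappa$, and $v\to\infty$ as $\kappa\to1/2$.*

*(b) The function*
$$J(g,q)=\log u+\tfrac12(w-1)-\frac v{2\tau}(L-\kappa)$$
*satisfies $\langle J\rangle=\ell$, $\ \langle J_{gg}\rangle=\langle J_q\rangle=0$ and $\langle(J-\ell)M\rangle=\sigma^2$.*

*(c) We have $v/3\le\sigma^2\le v/2$ and $2\ell\ge-\log(1-\kappa)$. As $\kappa\to0$, each of $v,\tau,2\sigma^2$ is $\kappa+O(\kappa^2)$, and $2\ell=\kappa+\kappa^2/2+O(\kappa^3)$.*

*Proof.* (a) For fixed $v$, $\langle w\rangle$ decreases from $\infty$ to $0$ in $\tau$. By (2.3), the equation $\langle w\rangle=1$ defines a smooth increasing curve $\tau(v)$, along which $\langle L\rangle$ has positive derivative. By (2.2), $\langle L\rangle\to1/2$ as $v\to\infty$.

Let $v\to0$ with $v/2\le\tau\le2v$. The region $|g|>1/2$ contributes an exponentially small amount to our averages, and our functions are analytic near $(0,0)$. Taylor expansion gives
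$$\langle w\rangle=1+v-\tau+O(v^2),\qquad \langle L\rangle,\ \langle w^2L\rangle=\tau+O(v^2),\qquad \langle w_g^2\rangle=1+O(v).$$
So $\tau(v)=v+O(v^2)$ and $\langle L\rangle\to0$ along the curve. This proves (a) and the expansions of $v$ and $\tau$.

(b) At $q=\tau$ the derivative formulas give
$$J_{gg}=-gr^{-3}+v(r^{-3})_g,\qquad 2\tau J_q=1-w-gr^{-1}+v(r^{-1})_g .$$
Both have mean zero. Also $J-M=\text{const}-\frac12(gw-vw_g)$, where $gw-vw_g$ has mean zero, and
$$\langle(gw-vw_g)M\rangle=vB=\kappa v^2/\tau^2.$$

(c) By (b), $d\langle\log u\rangle=(v/2\tau)\,d\langle L\rangle$ along the curve. Hence
$$2\ell'=v/\tau=B/A=1+\langle w^2L\rangle/A=1+\kappa+O(\kappa^2).$$
Jensen's inequality gives $\tau B=\langle L/(1-L)\rangle\ge\kappa/(1-\kappa)$, so $2\ell'\ge1/(1-\kappa)$. Integrate, using $\ell(0+)=0$.

Let $c_j$ be the orthonormal Hermite coefficients of $M(\sqrt v\xi,\tau)$. Then $c_1^2=v$ and
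$$\sum j(j-1)c_j^2=v^2\langle w_g^2\rangle=\frac{v^2\langle L^2\rangle}{\tau^2}\le\frac{\kappa v^2}{\tau^2}=\sum jc_j^2 .$$
Thus $\sum_{j\ge3}j(j-2)c_j^2\le v$, while $2\sigma^2=v-\sum_{j\ge3}(j-2)c_j^2$. The last sum is at most $v/3$. It is also at most $v^2\langle w_g^2\rangle$, which is $O(v^2)$ as $\kappa\to0$. ∎

## 3. Preliminaries

Until the end of Section 6 we work along a regular sequence, with $\kappa=p/n\le\kappa_0<1/2$.

**Notation.** Write $U\prec a$, or $U=O_\prec(a)$, if for all $k$ and $\epsilon>0$ we have $(\mathbb E|U|^k)^{1/k}\le n^\epsilon a$ for large $n$. Write $U\approx V$ if $U-V\prec n^{-1/2}$. The relation $\prec$ respects sums, products, conditional expectations, and maxima over polynomially many variables.

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-C})$ for every $C$. A deterministic sequence $\omega\to\infty$ is *slow* if $\omega=n^{o(1)}$. If $U\prec a$, then by diagonalization $|U|\le\omega a$ w.o.p. for some slow $\omega$. The converse holds if $U\prec n^C$ and $a\ge n^{-C}$ for some $C$.

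Passing to subsequences, we may assume one of two cases:

* **Case I:** $1/\kappa\prec1$.
* **Case II:** $\kappa\le n^{-c}$ for some $c>0$.

By affine invariance, we test the value $0$ with data $X_i=Z_i+\delta$. In Case II we take $\delta=0$. In Case I we allow $\delta\prec n^{-1/4}$, for use in Theorem C.

The sample size will be $N=n+j$, where $j$ is an arbitrary fixed integer; all statements hold for each such $j$. The letters $x,z$ denote further independent observations, and $\mathbb E_x$ integrates over $x$ only.

**Moment bounds.** Regularity gives, uniformly in deterministic $K$,
$$x^\top Kx-\operatorname{tr}K\prec|K|,\qquad Kx\prec|K|. \tag{3.1}$$
The second bound follows from the first applied to $K^\top K$, and allows rectangular $K$. By conditioning, both apply to random $K$ independent of $x$.

For a scalar random variable $\psi$ define
$$m[\psi]=\mathbb E_x[\psi x],\qquad D[\psi]=\mathbb E_x[\psi(xx^\top-I)],\qquad T[\psi]=\mathbb E_x[\psi x^{\otimes3}].$$
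We use the same notation when integrating over $z$. If $\psi\prec a$, then
$$m[\psi]\prec a,\qquad D[\psi]\prec a,\qquad T[\psi]\prec\sqrt p\,a. \tag{3.2}$$
The first two bounds follow from (3.1) by duality and Cauchy–Schwarz. The third follows from $|T[\psi]|^2\le2\sum_j|D[x_j\psi]|^2+2p|m[\psi]|^2$.

**Concentration.** Let $U$ be a vector-valued symmetric function of the sample, and let $U'$ not depend on the last observation. Burkholder's inequality for the Doob martingale shows that
$$U-U'\prec a\quad\Longrightarrow\quad U-\mathbb EU\prec\sqrt n\,a. \tag{3.3}$$
With $\bar Z=n^{-1}\sum_{i\le N}Z_i$, we have
$$\bar Z\prec\sqrt\kappa,\qquad|\bar Z|^2-\kappa\prec\sqrt p/n,\qquad\Big\|n^{-1}\sum Z_iZ_i^\top-I\Big\|\prec\sqrt\kappa. \tag{3.4}$$
The first two follow from (3.3). The third is the matrix Bernstein inequality, after truncation at $|Z_i|^2\le n^\epsilon p$. In particular the data matrix $X$ satisfies $\|X\|\prec\sqrt n$. Define $\bar X$ in the same way as $\bar Z$.

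**Lemma 2.** *For some slow $\omega$, w.o.p., $\sum_i|X_i\cdot e|\ge n|e|/\omega$ for all $e\in\mathbb R^p$.*

*Proof.* It suffices to prove the lower bound $\theta n|e|$ for $\theta=n^{-\epsilon}$, with $\epsilon<1/4$ fixed. Let $n_1=\lfloor3n/4\rfloor$ and
$$G=\Big(\sum_{i\le n_1}X_iX_i^\top+\theta nI\Big)^{-1}.$$
Define $G_i$ by omitting $X_i$. Then $0\le\operatorname{tr}G_i-\operatorname{tr}G\le1/(\theta n)$, and by (3.1),
$$a_i:=X_i^\top G_iX_i=\operatorname{tr}G+O_\prec(\theta^{-1}n^{-1/2}).$$
Since $\sum a_i/(1+a_i)=\sum X_i^\top GX_i\le p\le n/2$, we get $\operatorname{tr}G\le3$ w.o.p. Therefore $G$, $G_i$ and $GX_i=G_iX_i/(1+a_i)$ are all $O_\prec((\theta n)^{-1/2})$.

Let $\mathcal S$ be the set of unit vectors $e$ with $\sum_{i\le n_1}|X_i\cdot e|\le\theta n$. Only these vectors remain to be treated. Let $y=\sum_{i>n_1}\pm X_i$, with independent random signs. The identity
$$y\cdot e=\sum_{i\le n_1}(y\cdot GX_i)(X_i\cdot e)+\theta n\,(Gy)\cdot e$$
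and the bounds $y\cdot GX_i\prec\theta^{-1/2}$, $Gy\prec\theta^{-1/2}$ give $\sup_{\mathcal S}|y\cdot e|\prec n\sqrt\theta$.

Condition on the first $n_1$ observations. Symmetrization and contraction in $L^k$ [13, Lemma 6.3 and Theorem 4.12] give
$$\sup_{e\in\mathcal S}\Big|\sum_{i>n_1}\big(|X_i\cdot e|-\mathbb E|x\cdot e|\big)\Big|\prec n\sqrt\theta .$$
By Hölder's inequality, $\mathbb E|x\cdot e|\ge(\mathbb E|x\cdot e|^4)^{-1/2}\ge n^{-o(1)}$. So w.o.p. $\sum_{i>n_1}|X_i\cdot e|\ge\theta n$ on $\mathcal S$. ∎

## 4. Adding one observation

By convex duality, $W(0)=2\sup_\lambda\sum_{i\le n}\log(1+\lambda\cdot X_i)$ [22]. For $n^{-10}\le\eta\le1$, let $\lambda$ be the maximizer and $F$ the maximum of
$$\mathcal G(\lambda)=\sum_{i\le N}\log(1+\lambda\cdot X_i)-\tfrac12n\eta|\lambda|^2 .$$
Put $s_i=\lambda\cdot X_i$, $u_i=1+s_i$ and $w_i=1/u_i$. Let $Y$ have rows $Y_i=w_iX_i$, and set
$$R=(Y^\top Y+n\eta I)^{-1},\qquad L_i=Y_i^\top RY_i.$$
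Then
$$\sum w_iX_i=n\eta\lambda,\qquad\sum(1-w_i)=n\eta|\lambda|^2,\qquad\sum L_i=p-n\eta\operatorname{tr}R. \tag{4.1}$$
Since $F\ge0$, we have $|\lambda|\le2|\bar X|/\eta$. Also $\sum w_i\le N$ and $\|R\|\le1/(n\eta)$. All variables below are therefore $O_\prec(n^C)$ for some $C$, so we may pass freely between w.o.p. bounds and moment bounds.

In Lemmas 3 and 4 we assume
$$\lambda\prec1. \tag{H}$$
This holds if $1/\eta\prec1$. It also holds in Case II. Indeed, (4.1) gives $\sum w_is_i^2\le\sum s_i\le n|\bar X||\lambda|$. By Lemma 2 and Cauchy–Schwarz,
$$(n|\lambda|/\omega)^2\le\sum w_is_i^2\sum u_i\le n|\bar X||\lambda|\,(N+n|\bar X||\lambda|).$$
So in Case II, w.o.p. and simultaneously for all $\eta>0$,
$$|\lambda|\le4\omega^2|\bar X|\prec\sqrt\kappa. \tag{4.2}$$

Under (H), $\sum u_i^2\prec n$. Lemma 2 gives $(n|e|/\omega)^2\le|Ye|^2\sum u_i^2$, whence
$$\|R\|\prec n^{-1},\qquad \|RY^\top\|\le\|R\|^{1/2}\prec n^{-1/2},\qquad\|YRY^\top\|\le1. \tag{4.3}$$
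Fewer than $p/2$ weights exceed $2N/p$. Thus at least $p/2$ eigenvalues of $R^{-1}$ are at most $(2N/p)^2\|X\|^2+n$, and $1/\operatorname{tr}R\prec\kappa^{-3}$. Put $\tau_0=\mathbb E\operatorname{tr}R$.

For an independent observation $x$ define
$$g_x=\lambda\cdot x,\qquad q_x=x^\top Rx,\qquad b_x=YRx,\qquad\Theta_x=\sum_j(b_x)_j^3 .$$
By (3.1), $g_x\prec1$, $q_x\approx\operatorname{tr}R$, $\|b_x\|_\infty\prec n^{-1/2}$ and $\Theta_x\prec n^{-1/2}$. Powers and quotients of vectors are taken coordinatewise.

**Test functions and a cutoff.** A *test function* is a smooth $f=f_n$ on $\mathbb R\times[0,\infty)$ such that $f$ and each of its derivatives is bounded by $n^{o(1)}$ times a fixed polynomial in $|g|$ and $q$.

The function $w$ is singular at $q=0$, $g\le-1$. To remove the singularity, take a smooth $\zeta$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Multiply $w,\log u,L,M,J$ by $1-\zeta(\omega_1q)\zeta(2h)$, with $\omega_1$ slow. The products are test functions, and we keep the same names for them. The cutoff is harmless in both cases:

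* In Case I, choose $\omega_1$ so that $\tau_0$, $\tau$ and (w.o.p.) $q_x$ exceed $2/\omega_1$. The cutoff then equals $1$ at these values of $q$.
* In Case II, $g_x\prec\sqrt\kappa$. Every Gaussian average used below has variance $O_\prec(\kappa)$, mean $O_\prec(\sqrt\kappa)$, and, when the cutoff is removed, $q\ge n^{-4}$. The cutoff changes these quantities by $O_\prec(n^{-C})$ for every $C$.

Now add $z$ to the sample, and mark the new quantities by $+$. Let $t=w^+_{N+1}$, $L^+=L^+_{N+1}$ and $d=\lambda^+-\lambda$.

**Lemma 3.** *Assume* (H).

*(a) We have $t\prec1$, $\ d=tRz+O_\prec(n^{-1})$ and $z\cdot d=tq_z+t^2\Theta_z+O_\prec(n^{-1})$. Also $0\le z\cdot d\le2tq_z$ w.o.p.*

*(b) We have $R^+z=Rz/(1+t^2q_z)+O_\prec(n^{-1})$ and*
$$R^+-R=2tRY^\top\operatorname{diag}(b_z)YR-\frac{t^2Rzz^\top R}{1+t^2q_z}+O_\prec(n^{-3/2}).$$
*Both $R^+-R$ and its trace are $O_\prec(n^{-1})$.*

*(c) Each of $t,\ -\log t,\ L^+$ has the form $f(g_z,q_z)+f_1(g_z,q_z)\Theta_z+O_\prec(n^{-1})$, where $f=w,\ \log u,\ L$ respectively and $f_1$ is a test function.*

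*(d) We have $F^+-F\approx M(g_z,q_z)$ and $|F^+-F+\log t|\le t\,z\cdot d$.*

*Proof.* Drop the subscript $z$.

(a) For $s\ge0$ let $\lambda+d(s)$ maximize $\lambda'\mapsto\mathcal G(\lambda')+s\,z\cdot\lambda'$. Then $d(s)$ is continuous, $z\cdot d(s)$ is nondecreasing, $d=d(t)$, and $1/t=1+g+z\cdot d$. With $y=Yd(s)$, the stationarity condition reads
$$d(s)=sRz+RY^\top\frac{y^2}{1+y}. \tag{4.4}$$
Work on the event $\|b\|_\infty\le n^{-0.49}$, and let $s\le n^{0.01}$ and $e=y-sb$. As long as $|e|\le1/8$, we have $\|y\|_\infty\le1/2$, and (4.4) gives
$$|e|\le2|y^2|\le4s^2\sqrt N\|b\|_\infty^2+4|e|^2 .$$
By continuity from $s=0$, it follows that
$$|e|\le8s^2\sqrt N\|b\|_\infty^2=o(1)\qquad\text{for all }s\le n^{0.01}. \tag{4.5}$$
In this range, (4.4) then gives $z\cdot d(s)\ge sq-1$.

In Case II, $t\le1/(1+g)\le2$ w.o.p. In Case I, if $t>n^\epsilon$ with $\epsilon\le0.01$, then $1>1/t\ge g+n^\epsilon q$, which fails w.o.p. So $t\prec1$.

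Take $s=t$. By (4.5), $e\prec n^{-1/2}$ and $\|y\|_\infty\prec n^{-1/2}$. Hence, in Euclidean norm,
$$y^2/(1+y)=t^2b^2+O_\prec(n^{-1}),\qquad b^2\prec n^{-1/2}.$$
Both expansions now follow from (4.4). Finally, w.o.p.,
$$t\,z\cdot d=\sum_j\frac{y_j^2}{1+y_j}+n\eta|d|^2\ge\tfrac12d^\top R^{-1}d, \tag{4.6}$$
and $(z\cdot d)^2\le q\,d^\top R^{-1}d$. This gives $z\cdot d\le2tq$.

(b) We have $(R^+)^{-1}=\tilde R^{-1}+t^2zz^\top$, where $\tilde R^{-1}=R^{-1}+Y^\top\Lambda Y$ and
$$\Lambda=\operatorname{diag}\big((1+y)^{-2}-1\big)=-2t\operatorname{diag}(b)+O_\prec(n^{-1/2}).$$
The error here is in Frobenius norm, and $\|\Lambda\|\prec n^{-1/2}$. The Neumann series gives $\|\tilde R-R+RY^\top\Lambda YR\|\prec n^{-2}$. Therefore
$$\tilde R-R=2tRY^\top\operatorname{diag}(b)YR+O_\prec(n^{-3/2}),\qquad \tilde Rz=Rz+O_\prec(n^{-1}),$$
$$\tilde q:=z^\top\tilde Rz=q+2t\Theta+O_\prec(n^{-1}).$$
The Sherman–Morrison formula gives both expansions, and (4.3) gives $R^+-R\prec n^{-1}$.

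For the trace, put $a_j=|RY_j|^2\le\|R\|$. Then $\operatorname{tr}(RY^\top\operatorname{diag}(b)YR)=z\cdot RY^\top a\prec n^{-1}$, because $RY^\top a\prec n^{-1}$ is independent of $z$. The other two terms also have trace $O_\prec(n^{-1})$.

(c) By (a), $1/t=1+\tilde g+tq$ with $\tilde g=g+t^2\Theta+O_\prec(n^{-1})$. That is, $t=w(\tilde g,q)$ w.o.p. Also $L^+=t^2\tilde q/(1+t^2\tilde q)$. Apply Taylor's formula, using $\Theta\prec n^{-1/2}$.

(d) We have
$$F^+-F+\log t=\mathcal G(\lambda+d)-\mathcal G(\lambda)=\sum_j\big(\log(1+y_j)-y_j\big)-\tfrac12n\eta|d|^2 .$$
By concavity this lies in $[-t\,z\cdot d,0]$. By the equality in (4.6), it is $-\frac12t\,z\cdot d+O(\sum|y_j|^3)\approx-\frac12t^2q$. ∎

## 5. First-order analysis

Define
$$A_0=-\mathbb Ew_g(g_x,\tau_0),\qquad B_0=\mathbb Ew(g_x,\tau_0)^2,\qquad v_0=\frac{\tau_0B_0}{A_0+\eta},$$
and write $\langle\cdot\rangle_0=\langle\cdot\rangle_{v_0,\tau_0}$. Under (H), the formula $-w_g=1/(u^2+q)$ gives $1/A_0\prec1$, so $v_0\prec\kappa$. Test functions written without arguments are evaluated at $(g_x,q_x)$.

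**Lemma 4.** *Assume* (H). *For every test function $f$,*
$$q_x\approx\tau_0,\qquad|\lambda|^2\approx v_0,\qquad\mathbb E_xf\approx\langle f\rangle_0,\qquad m[f]\approx\langle f_g\rangle_0\lambda+\langle f\rangle_0\delta.$$
*Moreover $(A_0+\eta)\mathbb E\lambda\approx\langle w\rangle_0\delta$, and*
$$\langle w\rangle_0\approx1-\eta v_0,\qquad\langle L\rangle_0\approx\kappa-\eta\tau_0. \tag{5.1}$$

*Proof.* **Step 1: concentration.** By Lemma 3(a), $d\prec n^{-1/2}$, and
$$Kd\prec n^{-1}\quad\text{for any row vector or matrix }K\prec1\text{ independent of }z. \tag{5.2}$$
So adding an observation changes $|\lambda|^2$, as well as $\operatorname{tr}R$, by $O_\prec(n^{-1})$. By (3.3), $|\lambda|^2\approx\mathbb E|\lambda|^2$ and $q_x\approx\tau_0$. We may therefore set $q=\tau_0$ and regard $f$ as a function of $g$ alone.

We have $f(g_x^+)-f(g_x)=f'(g_x)\,x\cdot d+O_\prec(n^{-1})$. By (3.2) and (5.2), the increment of $\mathbb E_xf$ is $m[f']\cdot d+O_\prec(n^{-1})\prec n^{-1}$. Hence $\mathbb E_xf\approx\mathbb Ef$.

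The increment of $m[f]$ is
$$(\mathbb E_xf')d+D[f']d+O_\prec(n^{-1})=(\mathbb Ef')d+O_\prec(n^{-1}).$$
Applying (3.3) to $m[f]-(\mathbb Ef')\lambda$, with the number $\mathbb Ef'$ held fixed, gives
$$m[f]\approx(\mathbb Ef')\lambda+\nu_f,\qquad\nu_f:=\mathbb Em[f]-(\mathbb Ef')\mathbb E\lambda\prec1. \tag{5.3}$$

**Step 2: a Stein identity.** Let $\varphi(g,x)$ and its first two $g$-derivatives be bounded by $\Psi(x)(1+|g|)^C$, where $\Psi(x)\prec1$. Take the inner product of the first identity in (4.1), for the enlarged sample, with $\varphi(g_x^+,x)x$. By exchangeability,
$$\mathbb E[t(z\cdot x)\varphi(g_x^+,x)]\approx\eta\,\mathbb E[g_x\varphi],$$
where $\varphi=\varphi(g_x,x)$. Since $z\cdot x\prec\sqrt n$, Lemma 3(a) shows that the left side is
$$\approx\mathbb E\big[\varphi\;x\cdot\mathbb E_z(tz)\big]+\mathbb E\big[\varphi_g\;x^\top R\,\mathbb E_z(t^2zz^\top)x\big].$$
Now $t\approx w(g_z,\tau_0)$, so (5.3) gives $\mathbb E_z(tz)\approx-A_0\lambda+\nu_w$. Also $\mathbb E_z(t^2zz^\top)=(\mathbb E_zt^2)I+D[t^2]$, where $\mathbb E_zt^2\approx B_0$. By (3.1), (3.2) and $|R|\prec n^{-1/2}$, we have $x^\top RD[t^2]x\approx0$. With $\gamma=\nu_w/(A_0+\eta)\prec1$, we conclude that
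$$\mathbb E[(g_x-\gamma\cdot x)\varphi-v_0\varphi_g]\approx0. \tag{5.4}$$

Put $\bar f(y)=\mathbb Ef(y+\sqrt{v_0}\xi)$. The Stein equation $(g-y)\varphi-v_0\varphi_g=f(g)-\bar f(y)$ is solved by
$$\varphi=\int_0^1\mathbb Ef'\Big(y+s(g-y)+\sqrt{(1-s^2)v_0}\,\xi\Big)\,ds. \tag{5.5}$$
Use this in (5.4) with $y=\gamma\cdot x$, first alone and then multiplied by $e\cdot x$ for an arbitrary unit vector $e$. This gives
$$\mathbb Ef\approx\mathbb E\bar f(\gamma\cdot x),\qquad\mathbb Em[f]\approx\mathbb E[x\bar f(\gamma\cdot x)]. \tag{5.6}$$

**Step 3: $\gamma$ is small.** Taking $f(g)=g$ in (5.6) gives $\mathbb E\lambda\approx\gamma$. In particular $\gamma\prec\sqrt\kappa$ in Case II, so in both cases we may remove the cutoff from $\bar w$. By (4.1), $\mathbb Em[w]\approx\eta\mathbb E\lambda$. Hence, with $y=\gamma\cdot x$,
$$\mathbb E\big[y(\bar w(0)-\bar w(y))\big]+\eta|\gamma|^2=\bar w(0)\,\gamma\cdot\delta+O_\prec(|\gamma|n^{-1/2}).$$
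The formula for $w_g$ gives $-\bar w'(y)\ge1/(\omega(1+y^2))$ for a slow $\omega$. So the first term is at least
$$\mathbb E\frac{y^2}{\omega(1+y^2)}\ge\frac{(\mathbb Ey^2)^2}{\omega\,\mathbb E(y^2+y^4)}\ge n^{-o(1)}|\gamma|^2 .$$
Thus $\gamma\prec|\delta|+n^{-1/2}\prec n^{-1/4}$.

Expanding (5.6) to first order now gives $\mathbb Ef\approx\langle f\rangle_0$ and $\mathbb Em[f]\approx\langle f\rangle_0\delta+\langle f'\rangle_0\gamma$. Hence $\nu_f\approx\langle f\rangle_0\delta$. This proves the claims about $\mathbb E_xf$, $m[f]$ and $\mathbb E\lambda$. The choice $f=g^2$ gives $|\lambda|^2\approx v_0$. For (5.1), take expectations in the last two identities of (4.1) for the enlarged sample, and use Lemma 3(c). ∎

The next proposition removes (H). It rests on (2.2), which is where the threshold $1/2$ enters.

**Proposition 5.** *Let $\eta=n^{-10}$. Then* (H) *holds, $(v_0,\tau_0)\approx(v,\tau)$, and for $N=n$ we have $|W(0)-2F|\le n^{-8}$ w.o.p.*

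*Proof.* We first show that w.o.p. the maximizers for all $\eta>0$ have norm at most one slow sequence. In Case II this is (4.2).

In Case I, choose a slow $\omega$ for which Lemma 2 and $\|X\|\le\omega\sqrt n$ hold w.o.p. Temporarily take $\eta=\omega^{-5}$, so that (H) holds. By (5.1) and (2.2),
$$P(|\xi|<v_0^{-1/2})\ge1-2\kappa_0-o(1).$$
So $v_0\le C$, and $|\lambda|\le C$ w.o.p.

Let $e$ be any vector with $e\cdot X_i\ge-1$ for all $i$. By (4.1),
$$\sum w_i|e\cdot X_i|\le\sum w_i(e\cdot X_i+2)\le Cn(\eta|e|+1).$$
Also $\sum u_i|e\cdot X_i|\le C\omega^2n|e|$. Lemma 2 and Cauchy–Schwarz give
$$(n|e|/\omega)^2\le C\omega^2n^2|e|(\eta|e|+1),$$
so $|e|\le C\omega^4$. Thus the whole domain of $\mathcal G$ lies in a ball of slow radius.

Now take $\eta=n^{-10}$. Then (H) holds. Comparing $F$ with the maximum for a penalty $\eta'\downarrow0$ gives the claim about $W(0)$.

By (5.1), $(v_0,\tau_0)$ solves (1.1) up to $O_\prec(n^{-1/2})$. As before $v_0\le C$, and $\tau_0\langle w\rangle_0\le\langle|h|\rangle_0+\sqrt{\tau_0}$ gives $\tau_0\le C$. Average the Jacobian of $(\langle w\rangle,\langle L\rangle)$ over the segment from $(v,\tau)$ to $(v_0,\tau_0)$. Its entries are $O_\prec(1)$, being Gaussian averages of test functions up to negligible errors. By (2.3), its determinant is bounded away from zero. Hence $(v_0,\tau_0)\approx(v,\tau)$. ∎

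From now on $\eta=n^{-10}$, and Lemma 4 holds with $(v,\tau,A)$ in place of $(v_0,\tau_0,A_0)$.

## 6. A Stein identity with error $n^{-1}$

In this section $\delta=0$. Let $\psi_1\prec1$ depend only on the sample and $z$, and let $\psi_2\prec1$ depend only on the sample and $x$. By (3.2) and (4.3),
$$\mathbb E_x\mathbb E_z\big[\psi_1\psi_2(z\cdot x)(z^\top Rx)^2\big]=T[\psi_1]\cdot(I\otimes R\otimes R)T[\psi_2]\prec n^{-1}, \tag{6.1}$$
$$\mathbb E_x\mathbb E_z\big[\psi_1\psi_2(z^\top Rx)^3\big]=T[\psi_1]\cdot R^{\otimes3}T[\psi_2]\prec n^{-2}. \tag{6.2}$$
Each bound gains a factor $n^{-1/2}$ over taking absolute values.

**Lemma 6.** *If $\Phi$ is a bounded symmetric function of the sample and $f$ is a test function, then $\mathbb E[\Phi f\Theta_x]\prec n^{-1}$.*

*Proof.* Since $N-n$ is arbitrary, we may prove this for the enlarged sample. By exchangeability, the expectation is then
$$(N+1)\,\mathbb E\big[\Phi\,f(g_x^+,q_x^+)\,(t\,z^\top R^+x)^3\big].$$
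By Lemma 3, the integrand equals
$$\Phi\,\Big(\frac t{1+t^2q_z}\Big)^3f(g_x,q_x)\,(z^\top Rx)^3+O_\prec(n^{-2}).$$
Apply (6.2). ∎

**Lemma 7.** *Let $\Phi$ and $\Phi^+$ be bounded symmetric functions of the sample and the enlarged sample, with $\Phi^+\approx\Phi$. If $f$ is a test function with $\langle f_g\rangle\approx0$, then*
$$\mathbb E\Big[\Phi\Big(g_xf-\frac v\tau q_xf_g\Big)\Big]\prec n^{-1}.$$

*Proof.* Put $\psi=\Phi^+t\approx\Phi\,w(g_z,\tau)$. By Lemma 4 and (3.2),
$$\mathbb E_z[\psi z]\approx-A\Phi\lambda,\qquad\mathbb E_z[\psi t]\approx B\Phi,\qquad m[f]\approx0,\qquad\mathbb E_xf_g\approx0. \tag{6.3}$$
By (4.1) and exchangeability, $\mathbb E[\psi(z\cdot x)f(g_x^+,q_x^+)]\prec\eta$. Lemma 3 gives $x\cdot d\prec n^{-1/2}$ and $q_x^+-q_x\prec n^{-1}$. Taylor's formula therefore yields
$$\mathbb E\Big[\psi\,(z\cdot x)\Big(f+f_g\,x\cdot d+\tfrac12f_{gg}\,x^\top dd^\top x+f_q\,x^\top(R^+-R)x\Big)\Big]\prec n^{-1}. \tag{6.4}$$
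We evaluate the four terms up to $O_\prec(n^{-1})$.

*First term.* It is $\mathbb E[\mathbb E_z(\psi z)\cdot m[f]]$. Because $m[f]\approx0$, (6.3) allows us to replace it by
$$-A\,\mathbb E[\Phi\,\lambda\cdot m[f]]=-A\,\mathbb E[\Phi g_xf].$$

*Second term.* It is $\mathbb E[\psi\,z^\top Hd]$, where
$$H=\mathbb E_x[f_gxx^\top]=(\mathbb E_xf_g)I+D[f_g]\prec1.$$
The matrix $H$ is independent of $z$. Thus $Hz\prec1$ and $HR\prec n^{-1}$, and
$$z^\top Hd=t\,z^\top HRz+O_\prec(n^{-1})=t\operatorname{tr}(HR)+O_\prec(n^{-1}).$$
Here $\operatorname{tr}(HR)=\mathbb E_x[q_xf_g]$, and its absolute value is at most $|H||R|\prec n^{-1/2}$. By (6.3), the second term is $B\,\mathbb E[\Phi q_xf_g]$.

*Third and fourth terms.* Let $\tilde f$ be a test function, and let $K\prec n^{-3/2}$ be a matrix independent of $x$. Since $T[\tilde f]$ is independent of $z$, the matrix $T[\tilde f]z$ is $O_\prec(\sqrt n)$ by (3.1) and (3.2). So
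$$\mathbb E_x[\tilde f\,(z\cdot x)\,x^\top Kx]=(T[\tilde f]z)\cdot K\prec n^{-1}.$$
We may therefore replace $dd^\top$ by $t^2Rzz^\top R$, and drop the remainder in Lemma 3(b). The two terms containing $Rzz^\top R$ are $O_\prec(n^{-1})$ by (6.1). What remains is
$$2\,\mathbb E\big[\psi t\,f_q\,(z\cdot x)(z\cdot V)\big],\qquad V=RY^\top b_x^2 .$$
The vector $V$ is independent of $z$, and satisfies $V\prec n^{-1}$ and $x\cdot V=\Theta_x$. Also $D[\psi t]x\prec1$. Hence
$$\mathbb E_z[\psi t(z\cdot x)(z\cdot V)]=\mathbb E_z[\psi t]\,\Theta_x+V\cdot D[\psi t]x=B\Phi\Theta_x+O_\prec(n^{-1}).$$
By Lemma 6, this contribution is $O_\prec(n^{-1})$ as well.

Thus (6.4) says that $\mathbb E[\Phi(Ag_xf-Bq_xf_g)]\prec n^{-1}$. Divide by $A$, which is bounded away from zero by (2.1) and Lemma 1. ∎

Define
$$J^+=-\log t+\tfrac12(t-1)-\frac v{2\tau}(L^+-\kappa).$$

**Corollary 8.** *For $\Phi$ as in Lemma 7, $\mathbb E[\Phi(J^+-\ell)]\prec n^{-1}$.*

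*Proof.* By Lemmas 3(c) and 6, we may replace $J^+$ by $J(g_x,q_x)$. Put $c=v/\tau$, $\ \bar J(q)=\langle J\rangle_{cq,q}$ and
$$f(g,q)=\int_0^1\mathbb EJ_g\Big(sg+\sqrt{(1-s^2)cq}\,\xi,\ q\Big)\,ds .$$
Differentiation in the variance is given by the heat equation, so $f$ and $\bar J$ are test functions. As in (5.5),
$$gf-cqf_g=J-\bar J(q).$$
By Lemma 1(b), up to negligible cutoff errors,
$$\langle f_g\rangle=\tfrac12\langle J_{gg}\rangle=0,\qquad\bar J(\tau)=\ell,\qquad\bar J'(\tau)=\tfrac c2\langle J_{gg}\rangle+\langle J_q\rangle=0 .$$
Since $q_x\approx\tau$, we get $\bar J(q_x)-\ell\prec n^{-1}$. Lemma 7 completes the proof. ∎

## 7. Proofs of the theorems

### Proof of Theorem A

We first show that the Kolmogorov distance is $O_\prec(n^{-1/16})$ along any regular sequence. Here $\delta=0$.

**Expansions in Case II.** We have $g_z\prec\sqrt\kappa$ by (4.2), and $q_z,L^+\prec\kappa$ by (4.3). By Lemma 3(a),(d), $1/t=1+g_z+O_\prec(\kappa)$ and
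$$F^+-F=g_z+O_\prec(\kappa),\qquad J^+-\ell=\tfrac12g_z+O_\prec(\kappa). \tag{7.1}$$
By exchangeability, $\max_i|s_i|\prec\sqrt\kappa$. Substitute $w_i=1-s_i+w_is_i^2$ in (4.1) and use (3.4). This gives the first of the following relations, and expanding the logarithm gives the second:
$$\lambda=\bar X+O_\prec(\kappa),\qquad2F=n|\bar X|^2+O_\prec(n\kappa^{3/2}). \tag{7.2}$$

**The range $p\le n^{1/4}$.** By (7.2), Lemma 1(c) and Proposition 5, w.o.p.
$$\big|W^*-n|\bar X|^2\big|\le n^{-1/8+o(1)}.$$
Bentkus's theorem [2] bounds the error of the normal approximation to $\sqrt n\bar X$, over convex sets, by $Cp^{1/4}\mathbb E|Z|^3/\sqrt n\prec n^{-1/16}$. An interval of length $a$ has $\chi^2_p$-probability at most $C\sqrt a$. The claim follows.

**The range $p>n^{1/4}$.** Take $N=n-1$ and
$$S=\frac{F-n\ell}{\sigma\sqrt n},\qquad S^+=\frac{F^+-n\ell}{\sigma\sqrt n}.$$
Recall that $\sigma^2\asymp\kappa$. Both $F^+-F$ and $J^+-\ell$ are $O_\prec(\sqrt\kappa)$, by Lemma 3 in Case I and by (7.1) in Case II. In particular $S^+\approx S$.

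By (4.1), the sum of the analogues of $J^+$ over all $n$ observations is $F^++O_\prec(n^{-9})$. Let $\chi$ be a function bounded by $2$ together with its first two derivatives. Exchangeability and Taylor's formula give
$$\mathbb E[S^+\chi(S^+)]\approx\frac{\sqrt n}\sigma\,\mathbb E[(J^+-\ell)\chi(S)]+\frac1{\sigma^2}\,\mathbb E\big[(J^+-\ell)(F^+-F)\chi'(S)\big].$$
Apply Corollary 8 with $\Phi=\chi(S)$ and $\Phi^+=\chi(S^+)$. The first term is then $O_\prec(p^{-1/2})$.

For the second term, we claim that
$$\mathbb E_z[(J^+-\ell)(F^+-F)]=\sigma^2\big(1+O_\prec(n^{-1/8})\big).$$
If $\kappa\ge n^{-1/3}$, Lemmas 3, 4 and 1(b) show that the left side is $\approx\langle(J-\ell)M\rangle=\sigma^2$. The relative error is $O_\prec(n^{-1/6})$. If $\kappa<n^{-1/3}$, then (7.1), (7.2) and (3.4) show that it is
$$\tfrac12|\lambda|^2+O_\prec(\kappa^{3/2})=\tfrac12\kappa\big(1+O_\prec(\sqrt\kappa+p^{-1/2})\big).$$
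With Lemma 1(c), this proves the claim. Hence, uniformly in $\chi$,
$$\mathbb E[S^+\chi(S^+)-\chi'(S^+)]\prec n^{-1/8}.$$

By Stein's method [21], the supremum over such $\chi$ bounds the Wasserstein distance from $S^+$ to $N(0,1)$. The Kolmogorov distance is at most a constant times the square root of the Wasserstein distance, so it is $O_\prec(n^{-1/16})$.

By Proposition 5, $(W^*-p)/\sqrt{2p}=S^++O(n^{-8})$ w.o.p. By the Berry–Esseen theorem, $(\chi^2_p-p)/\sqrt{2p}$ is within $O(p^{-1/2})$ of $N(0,1)$. This proves the bound along regular sequences.

**Finitely many moments suffice.** Suppose Theorem A fails for every $k$. Choose a counterexample with $n_k\ge k$ for each $k$. Since $(Q_k)$ implies $(Q_j)$ for $j\le k$, a subsequence of these counterexamples is regular. Its Kolmogorov distances exceed $n^{-1/17}$, contradicting what we have just proved. ∎

### Proof of Theorem B

By (3.1) and (3.2), $\mathbb E|Z|^4=p^2+O_\prec(p)$ and $|\mathbb EZ^{\otimes3}|^2\prec p$. So $\beta_n=1+\kappa/2+O_\prec(n^{-1})$.

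Let $\beta$ be $1$ or $\beta_n$. By Theorem A, $(W/\beta-p)/\sqrt{2p}$ is within Kolmogorov distance $o(1)$ of
$$\Delta_n+c_n\frac{\chi_p^2-p}{\sqrt{2p}},\qquad\Delta_n=\frac{n(2\ell-\beta\kappa)}{\beta\sqrt{2p}},\quad c_n=\frac{\sqrt{2\sigma^2/\kappa}}\beta .$$
By Lemma 1, $c_n\asymp1$ and $c_n=1+O(\kappa)+o(1)$. The same lemma gives, on $(0,\kappa_0]$,
$$2\ell-\kappa\asymp\kappa^2,\qquad 2\ell-\kappa-\kappa^2/2\asymp\kappa^3.$$
Thus $\Delta_n\asymp p^{3/2}/n$ when $\beta=1$. When $\beta=\beta_n$, $\Delta_n$ is within $o(1)$ of a quantity of order $p^{5/2}/n^2$.

If $\Delta_n\to0$, then $\kappa\to0$ and $c_n\to1$, so the approximation holds. Otherwise, along a subsequence, $p\to\infty$ and $\Delta_n\ge c>0$. The two distribution functions then stay apart at $0$. ∎

### Proof of Theorem C

Let $F(s)$ and $\lambda_s$ correspond to the data $Z_i+s\delta$, for $0\le s\le1$ and $N=n$. The envelope theorem and (4.1) give
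$$F'(s)=n(1-\eta|\lambda_s|^2)\,\lambda_s\cdot\delta.$$
By (5.2) and (3.3), $(\lambda_s-\mathbb E\lambda_s)\cdot\delta\prec|\delta|n^{-1/2}$. By Lemma 4 and Proposition 5, $\mathbb E\lambda_s\approx s\delta/A=s\delta\tau/\kappa$. These estimates hold along every sequence $s=s_n$, so they are uniform in $s$. Integrating,
$$F(1)-F(0)=\frac{n|\delta|^2\tau}{2\kappa}+O_\prec(n^{1/4}).$$
Divide by $\sigma\sqrt n$ and apply Theorem A and Proposition 5 to obtain the limit law.

For Gaussian data, Hotelling's statistic is a multiple of a noncentral $F_{p,n-p}$ variable with noncentrality $n|\delta|^2$. Its standardized shift is therefore $\vartheta\sqrt{1-\kappa}$. The ratio of the two shifts is
$$\frac{\tau}{\sigma\sqrt{2\kappa(1-\kappa)}},$$
which tends to $1$ as $\kappa\to0$ by Lemma 1(c).

Finally let $\kappa\to1/2$, so that $v\to\infty$. From $2\tau w=r-h$, $\ \langle w\rangle=1$ and $|h|\le r\le|h|+2\sqrt\tau$, we get $\tau/\sqrt v\to(2\pi)^{-1/2}$. With $\xi_-=\max(-\xi,0)$, it follows that
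$$w\to\sqrt{2\pi}\,\xi_-,\qquad M/\sqrt v\to-\sqrt{\pi/2}\,\xi_-^2$$
in every $L^k$. As $\operatorname{Var}(\xi_-^2)=5/4$, we obtain $\sigma^2/v\to5\pi/8-\pi/2=\pi/8$. So $\tau/\sigma\to2/\pi$, and the ratio tends to $2\sqrt2/\pi$. ∎
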